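\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}^2}
\newcommand{\Pp}{\mathbb{P}^1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\sys}{\mathrm{sys}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cla}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Counting hyperbolic surfaces with the same geodesic lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Non-isometric hyperbolic surfaces can have the same set of lengths of closed geodesics. We determine how large such a family can be. Among surfaces of area $2\pi n$ and systole at least $n^{-o(1)}$, the largest family with a common length set has $n^{(1+o(1))n}$ members. It follows that a closed surface of genus $g$ and systole at least $g^{-o(1)}$ is isospectral to at most $g^{(2+o(1))g}$ surfaces. For these surfaces, this improves Parlier's bound of $g^{154g}$. The main tool is a counting theorem for $\PSL(\C)$-connections on a graph, which we deduce from the structure of approximate subgroups.
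\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main question}
By a \textbf{surface} we mean a complete, connected, orientable hyperbolic surface of finite area. Its area is $2\pi n$, where $-n$ is its Euler characteristic. The \textbf{length set} of a surface $X$ is
\[
 \Lambda(X) = \{\, l(\gamma) \mid \gamma \text{ is a closed geodesic on } X \,\}.
\]
Here geodesics need not be primitive, and multiplicities are ignored. The least element of $\Lambda(X)$ is the systole $\sys(X)$. Let $\F(X)$ be the set of isometry classes of surfaces with the same area and the same length set as $X$.

\begin{ques}
\label{ques:Main}
 If $X$ has area $2\pi n$, how large can $\F(X)$ be? If $X$ is closed, how many surfaces can be isospectral to $X$?
\end{ques}

Isospectral closed surfaces have the same area and the same length set, so an upper bound for the first part of the question is an upper bound for the second. The second part was studied by Buser, and is Problem 2 in \cite{Par18}. The first part is the form, at fixed area, of Lakeland's question of how many Fuchsian groups can have a prescribed trace set \cite{Lak17}. Section \ref{sec:History} describes what is known.

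\subsection{Main results}
Let $N(n,s)$ be the supremum of $\#\F(X)$ over all surfaces $X$ of area $2\pi n$ with $\sys(X) \geq s$. Theorems \ref{thm:Upper} and \ref{thm:Lower} below combine to give its growth rate.

\begin{theorem}
\label{thm:Main}
 Suppose $0 < s_n \leq 3$ and $s_n = n^{-o(1)}$. Then
 \[
  N(n,s_n) = n^{(1+o(1))n}.
 \]
\end{theorem}

In particular, $s_n$ may be a constant. The upper bound needs only an inclusion of length sets, and it improves when the genus is small.

\begin{theorem}
\label{thm:Upper}
 For each $\delta > 0$ there are $c > 0$ and $n_0$ with the following property. Let $n \geq n_0$, and let $X$ be a surface of area at most $2\pi n$ with $\sys(X) \geq n^{-c}$. Then for each $g \geq 0$, there are at most
 \[
  n^{2g + \delta n}
 \]
 isometry classes of surfaces $Y$ of genus $g$ and area $2\pi n$ with $\Lambda(Y) \subset \Lambda(X)$.
\end{theorem}

If $X$ is fixed and $n$ grows, the hypothesis on the systole holds automatically. So any one set of real numbers is the length set of at most $n^{(1+o(1))n}$ surfaces of area $2\pi n$. For closed surfaces $n = 2g-2$, and we obtain the following.

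\begin{cor}
\label{cor:Isospectral}
 For each $\delta > 0$ there are $c>0$ and $g_0$ so that a closed surface of genus $g \geq g_0$ and systole at least $g^{-c}$ is isospectral to at most $g^{(2+\delta)g}$ pairwise non-isometric surfaces.
\end{cor}

The lower bound is much easier. It is a quantitative form of a construction of Lakeland \cite{Lak17}.

\begin{theorem}
\label{thm:Lower}
 There is a universal constant $C$ so that for each $n \geq 3$, at least $(n-2)!/(Cn)$ pairwise non-isometric surfaces of area $2\pi n$ have the same length set as the thrice-punctured sphere.
\end{theorem}

These results settle the growth rate in the first part of Question \ref{ques:Main} for surfaces without very short geodesics. They do not settle the second part. There, Corollary \ref{cor:Isospectral} lowers the known exponent from $154$ to $2+o(1)$ under the same hypothesis on the systole, but it remains far from the known lower bound.

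\subsection{Other results of interest}
The main step in the proof is a statement about matrices, with no geometry in it. Graphs in this paper are finite, and may have loops and multiple edges. We write $\Pp$ for the Riemann sphere, and $\bar e$ for the reverse of an oriented edge or path $e$.

\begin{defi}
 A \textbf{connection} $A$ on a graph assigns an element $A_e \in \PSL(\C)$ to each oriented edge $e$, so that $A_{\bar e} = A_e^{-1}$. The \textbf{holonomy} of an edge path $p = e_1 \dots e_k$ is $A_p = A_{e_k} \cdots A_{e_1}$.
\end{defi}

If each of $N$ edges is allowed $q$ values, there are $q^N$ connections. We show that if every short path is also allowed only $q$ values, then there are far fewer, unless a definite fraction of the edges respects a choice of points of $\Pp$.

\begin{theorem}
\label{thm:Connections}
 For each $\delta > 0$ there are $K$, $q_0$ and $\epsilon > 0$ with the following property. Let $M$ be a connected graph with vertex set $U$ and with $N$ edges, where $\#U \leq \epsilon N$. Let $q \geq q_0$, and let $\A$ be a set of connections on $M$ so that:
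 \begin{itemize}
  \item[(a)] For each path $p$ with at most $K$ edges, $\#\{A_p \mid A \in \A\} \leq q$.
  \item[(b)] For each $A \in \A$ and all maps $\xi, \xi' : U \to \Pp$, at most $\epsilon N$ oriented edges $e : u \to v$ satisfy $A_e \xi_u = \xi'_v$.
 \end{itemize}
 Then $\#\A \leq q^{\delta N}$.
\end{theorem}

Some condition like (b) is needed. For example, one may let each edge carry any translation $z \mapsto z + j$ with $j$ an integer and $|j| \leq q/(3K)$. Then (a) holds, and there are $q^{(1-o(1))N}$ connections.

\section{Background and idea of proof}

\subsection{Prior work on Question \ref{ques:Main}}
\label{sec:History}
McKean proved that an isospectral family of closed surfaces is finite \cite{McK72}. The first non-trivial families are due to Vign\'eras \cite{Vig80}. Using the method of Sunada \cite{Sun85}, Brooks, Gornet and Gustafson found families of size $g^{c \log g}$ in a sequence of genera $g$ \cite{BGG98}.

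The first explicit upper bound was Buser's $e^{720g^2}$ \cite[Chapter 13]{Bus92}. Ungemach gave a bound for surfaces of finite area in terms of the topology and the systole \cite{Ung13}. Parlier then proved the bound $g^{154g}$, and noted that his results extend to finite area \cite{Par18}. This is the closest earlier work. He describes a surface by curves of length $O(\log g)$, each of which has only $g^{O(1)}$ possible lengths. We also use curves of logarithmic length. Parlier's theorem has no hypothesis on the systole, so ours does not replace it when there are very short geodesics.

Length sets are much coarser than length spectra. Leininger, McReynolds, Neumann and Reid showed that they do not determine the area \cite{LMNR07}. Schmutz \cite{Sch96} and Lakeland \cite{Lak17} found infinitely many Fuchsian groups with the trace set of a given congruence subgroup of $\PSL(\Z)$.

\subsection{Why the exponent 2 is a barrier}
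Theorem \ref{thm:Upper} is also sharp for closed surfaces. Let $X$ be a non-arithmetic closed surface of genus 2. Its fundamental group has $g^{(2+o(1))g}$ subgroups of index $g-1$ \cite{MP02}. It has finite index in its commensurator, so each isometry class of covers comes from $O(g)$ of these subgroups. All the covers have genus $g$, and their length sets lie in $\Lambda(X)$. So the exponent in Corollary \ref{cor:Isospectral} cannot be lowered by an argument that only uses an inclusion of length sets as in Theorem \ref{thm:Upper}.

\subsection{Further questions}
The surfaces in Theorem \ref{thm:Lower} have cusps, and the construction uses them.

\begin{ques}
 Are there $g^{(2-o(1))g}$ closed surfaces of genus $g$ with the same length set?
\end{ques}

\begin{ques}
 Does Theorem \ref{thm:Main} hold with no hypothesis on the systole?
\end{ques}

\subsection{Notation}
The letter $C$ denotes a large universal constant, which may change from line to line. We write a surface as $\Hh/\Gamma$, where $\Gamma < \PSL(\R)$ is discrete and torsion-free. We will use three standard facts about such a group. Its abelian subgroups are cyclic. The stabilizer in $\Gamma$ of a point of $\Pp$ is cyclic. Two non-commuting elements generate a non-elementary group, which fixes no point of $\Pp$ and has trivial centralizer in $\PSL(\C)$. (The trivial group counts as cyclic.)

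\subsection{Idea of proof of Theorem \ref{thm:Upper}}
The proof has three parts.

\subsubsection{Graphs corresponding to surfaces}
In Section \ref{sec:Spines}, we give each surface $Y$ a spine. This is a graph with $O(n)$ short edges that carries the fundamental group. In genus $g$ there are at most $C^n n^{2g}$ such graphs, and they account for the main term.

\subsubsection{Surfaces with the same spine give connections}
In Section \ref{sec:Connections}, we contract the spine onto a sparse set of vertices. Each surface gives a connection on the resulting graph. After we normalize it at each vertex, the holonomy of a short path is determined by 15 traces of curves of length $O(\log n)$. So it takes at most $q = n^{O(1)}$ values. Applied to single edges, this already gives a bound of the form $n^{O(n)}$.

\subsubsection{There are few connections}
To get from $n^{O(n)}$ to $n^{o(n)}$ surfaces for each spine, we use longer paths. If the edges really varied in many ways, their products would take too many values. Theorem \ref{thm:Connections} makes this precise, and is proved in Sections \ref{sec:Entropy} and \ref{sec:ProofConnections}. Section \ref{sec:ProofMain} puts the parts together and proves the lower bound.

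\section{Spines and geodesics}
\label{sec:Spines}

Call a primitive closed geodesic \textbf{short} if its length is less than $1/2$. By the collar lemma, the short geodesics on a surface of area $2\pi n$ are simple and disjoint, so there are at most $3n/2$ of them.

\begin{lem}
\label{lem:Spine}
 Let $Y$ have area $2\pi n$ and systole at least $s$, where $0 < s \leq 1$. There is a connected embedded graph $G \subset Y$ so that:
 \begin{enumerate}
  \item $G$ has at most $Cn$ edges, each of length at most $C\log(2/s)$.
  \item The injectivity radius of $Y$ at each vertex is at least $1/4$.
  \item If $Y$ is closed, then $Y \setminus G$ is a disc. Otherwise, it is a disjoint union of once-punctured discs.
  \item Every closed geodesic that is not an iterate of a short geodesic passes within distance $C$ of a vertex.
 \end{enumerate}
\end{lem}

We call $G$ a \textbf{spine} of $Y$. By (3), the map $\pi_1(G) \to \pi_1(Y)$ is onto, and $H_1(G) \to H_1(Y)$ is an isomorphism.

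\begin{proof}
 Around each short geodesic, remove the open collar bounded by two equidistant curves of length 1. Around each cusp, remove the open region bounded by a horocycle of length 1. By the thick-thin decomposition \cite[Chapter 4]{Bus92}, these regions are embedded and a definite distance apart, and the injectivity radius is at least $1/4$ on their complement $Y^0$. Thus $Y^0$ is a compact surface with uniformly bounded geometry and area at most $2\pi n$. So it has a triangulation with at most $Cn$ triangles, in which all edge lengths and all diameters of triangles are at most $C$.

 Take the 1-skeleton, and add one edge across each removed collar. A collar has width at most $2\log(2/s)$, so we can do this with edges of length at most $C\log(2/s)$. Every face of the resulting graph is a disc or a once-punctured disc. A closed geodesic that misses $Y^0$ lies in a collar, and so is an iterate of its core. Hence (1), (2) and (4) hold.

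 If $Y$ is closed, choose a spanning tree of the dual graph. Otherwise, choose a spanning forest of the dual graph with exactly one punctured face in each component. Delete the edges dual to it, keeping all vertices. This gives (3). The remaining graph is connected, because its faces become discs when the punctures are filled in.
\end{proof}

The next count is standard; compare \cite[Section 2]{KM12}.

\begin{lem}
\label{lem:CountSpines}
 The spines of surfaces of genus $g$ and area $2\pi n$ fall into at most $C^n n^{2g}$ isomorphism classes of graphs.
\end{lem}

\begin{proof}
 Fill in the punctures. Deleting the edges dual to a spanning tree of the dual graph leaves a subgraph $G'$ with one face. It is a spanning tree together with $2g$ further edges.

 Walk around this tree, and record in order when we first traverse a tree edge, when we traverse one for the second time, and when we pass an end of a further edge. This is a word of length at most $Cn$ in three letters. The word, together with a pairing of the $4g$ ends, determines $G'$ and its embedding. There are $(4g-1)!! \leq C^n n^{2g}$ pairings, as $2g \leq n+2$.

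 The deleted edges are disjoint chords in the face of $G'$. Walk around this face, and record when we pass a side, open a chord, or close a chord. This second word has length at most $Cn$, and determines $G$ from $G'$.
\end{proof}

We also need two estimates on lengths. The first is a version of \cite[Lemma 6.6.4]{Bus92}.

\begin{lem}
\label{lem:CountLengths}
 If $X$ has area at most $2\pi n$ and $\sys(X) \geq 1/n$, then for all $L > 0$,
 \[
  \#\big(\Lambda(X) \cap [0,L]\big) \leq Cn^2e^L.
 \]
\end{lem}

\begin{proof}
 Each short geodesic has at most $nL$ iterates of length at most $L$. By Lemma \ref{lem:Spine}(4), any other closed geodesic of length at most $L$ is freely homotopic to a loop of length at most $L + C$ based at one of $Cn$ vertices. The lifts of a vertex to $\Hh$ are $1/2$-separated. Comparing areas, there are at most $Ce^L$ homotopy classes of such loops at each vertex.
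\end{proof}

\begin{lem}
\label{lem:TwoLoops}
 Let $Y = \Hh/\Gamma$ have area $2\pi n$, and let $\tilde u \in \Hh$ be a lift of a vertex of its spine. There are two non-commuting elements of $\Gamma$ that each move $\tilde u$ a distance at most $2\log n + C$.
\end{lem}

\begin{proof}
 Suppose the elements that move $\tilde u$ less than $2L$ all commute. Then they generate a cyclic group. Its Dirichlet domain at $\tilde u$ is the complement of at most two half-planes, each at distance at least $1/4$ from $\tilde u$. So this domain contains sectors based at $\tilde u$ of total angle at least $1/C$. The part of its interior at distance less than $L$ from $\tilde u$ embeds in $Y$. Therefore $(\cosh L - 1)/C \leq 2\pi n$, and $L \leq \log n + C$.
\end{proof}

\section{Surfaces and connections}
\label{sec:Connections}

In this section we assume Theorem \ref{thm:Connections}, and use it to count the surfaces with a given spine.

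\begin{prop}
\label{prop:OneSpine}
 For each $\delta > 0$ there are $0 < c \leq 1$ and $n_0$ with the following property. Let $n \geq n_0$, let $X$ have area at most $2\pi n$ and $\sys(X) \geq n^{-c}$, and let $G$ be a graph. Consider the surfaces $Y$ of area $2\pi n$ so that $\Lambda(Y) \subset \Lambda(X)$, and so that $Y$ has a spine, for $s = n^{-c}$, isomorphic to $G$. They fall into at most $n^{\delta n}$ isometry classes.
\end{prop}

Let $\F$ contain one surface from each of these isometry classes. We may assume that $\F$ is not empty. For each $Y \in \F$, fix an identification of its spine with $G$.

\subsection{Contracting the spine}
Let $R$ be a positive integer, to be chosen later. Let $U$ be a maximal set of vertices of $G$ at pairwise combinatorial distance more than $2R$. If $\#U \geq 2$, the balls of radius $R$ about these vertices are disjoint, and each contains at least $R$ vertices. So
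\begin{equation}
\label{eq:FewVertices}
 \#U \leq 1 + Cn/R.
\end{equation}
Every vertex is within distance $2R$ of $U$. So a breadth-first search from $U$ gives a spanning forest with one tree rooted at each vertex of $U$, and with depth at most $2R$. Contract each tree to its root, and call the result $M$.

The graph $M$ is homotopy equivalent to $G$, whose first Betti number is at least $n+1$. So the number $N$ of edges of $M$ satisfies
\begin{equation}
\label{eq:Edges}
 n \leq N \leq C_0 n
\end{equation}
for a universal constant $C_0$. Each edge of $M$ corresponds to a path in $G$, from one root to another, with at most $4R+1$ edges. In this way we view paths in $M$ as paths on each $Y \in \F$.

\subsection{The connection of a surface}
Once and for all, choose a representative of each orbit of $\PSL(\C)$ acting by conjugation on pairs of its elements. Call these the \textbf{standard pairs}.

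Let $Y = \Hh/\Gamma \in \F$. For each $u \in U$, choose a lift $\tilde u \in \Hh$, and a pair $(\alpha_u, \beta_u)$ of elements of $\Gamma$ given by Lemma \ref{lem:TwoLoops}. Let $f_u \in \PSL(\C)$ be the element so that
\[
 P_u = f_u (\alpha_u, \beta_u) f_u^{-1}
\]
is a standard pair. Given a path $p$ in $M$ from $u$ to $v$, lift it to start at $\tilde u$. Let $\rho(p) \in \Gamma$ be the element that takes the endpoint of this lift to $\tilde v$, and set
\[
 A_p = f_v \, \rho(p) f_u^{-1}.
\]
These elements are the holonomies of a connection $A = A(Y)$ on $M$. Let
\[
 \A = \{A(Y) \mid Y \in \F\}.
\]
Note that the loops $\alpha_u$ and $\beta_u$ are chosen separately on each surface. They need not correspond to the same paths in $G$.

\begin{lem}
\label{lem:Injective}
 The map $Y \mapsto A(Y)$ is injective on $\F$.
\end{lem}

\begin{proof}
 The spine carries $\pi_1(Y)$, so the holonomies of the closed paths at $u$ form the group $f_u \Gamma f_u^{-1}$. Thus two surfaces with the same connection have groups that are conjugate in $\PSL(\C)$. A conjugating element preserves their common limit set $\R \cup \{\infty\}$. So it lies in $\mathrm{PGL}_2(\R)$, and the surfaces are isometric.
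\end{proof}

\subsection{Short paths have few holonomies}

\begin{lem}
\label{lem:FewValues}
 Suppose the path $p$ in $M$ has length at most $\log n$ on each $Y \in \F$. If $n$ is large enough, then $A_p$ takes at most $n^{240}$ values on $\A$.
\end{lem}

\begin{proof}
 Let $p$ run from $u$ to $v$. For $Y \in \F$, consider the quadruple
 \[
  (x_1,x_2,x_3,x_4) = \big(\alpha_u,\ \beta_u,\ \rho(p)^{-1}\alpha_v\rho(p),\ \rho(p)^{-1}\beta_v\rho(p)\big).
 \]
 Its conjugacy class determines $A_p$. Indeed, the class determines the standard pairs $P_u$ and $P_v$. Conjugating the quadruple by $f_u$ gives $(P_u, A_p^{-1}P_vA_p)$. Since $P_u$ has trivial centralizer, this is the only conjugate that begins with $P_u$. Since $P_v$ has trivial centralizer, it determines $A_p$.

 Lift each $x_i$ to $\mathrm{SL}_2(\C)$. We get an irreducible representation of a free group of rank 4. It is determined up to conjugacy by its character \cite[Proposition 1.5.2]{CS83}, and the character is determined by the traces of the 15 products $x_{i_1} \cdots x_{i_k}$ with $i_1 < \dots < i_k$ \cite{Hor72}.

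 The elements $x_1, x_2$ move $\tilde u$ at most $2\log n + C$, and $x_3, x_4$ move it at most $4\log n + C$. So for large $n$, each of the 15 products is an element of $\Gamma$ that moves $\tilde u$ at most $13\log n$. Its trace is either $\pm 2$, or $\pm 2\cosh(l/2)$ for some $l \in \Lambda(X)$ with $l \leq 13\log n$. By Lemma \ref{lem:CountLengths}, there are at most $n^{16}$ such numbers. So there are at most $(n^{16})^{15}$ conjugacy classes of quadruples.
\end{proof}

\subsection{Few edges respect a choice of points}

\begin{lem}
\label{lem:NonElementary}
 Let $A \in \A$, and let $\xi, \xi' : U \to \Pp$. At most $4\#U$ oriented edges $e : u \to v$ of $M$ satisfy $A_e\xi_u = \xi'_v$.
\end{lem}

\begin{proof}
 Let $A = A(Y)$, and consider the oriented edges in question. Whenever both orientations of an edge occur, discard one. At least half remain. Form a graph $B$ with vertex set $U \times \{0,1\}$, in which each remaining edge $e : u \to v$ joins $(u,0)$ to $(v,1)$. The natural map $B \to M$ is injective on edges. So it induces an injection
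 \[
  H_1(B) \to H_1(M) \cong H_1(Y).
 \]

 Label $(u,0)$ by $\xi_u$, and $(v,1)$ by $\xi'_v$. The holonomy of any path in $B$ takes the label of its initial vertex to the label of its final vertex. So the fundamental group of a component of $B$ maps to a subgroup of $\Gamma$ that fixes a point of $\Pp$. This subgroup is cyclic. Hence each component has first Betti number at most 1, and has no more edges than vertices. So $B$ has at most $2\#U$ edges.
\end{proof}

\subsection{Proof of Proposition \ref{prop:OneSpine}}
Let $K, q_0, \epsilon$ be given by Theorem \ref{thm:Connections} for $\delta' = \delta/(240C_0)$. By (\ref{eq:FewVertices}) and (\ref{eq:Edges}), we can choose $R$, depending only on $\delta$, so that $4\#U \leq \epsilon N$ for all large $n$. Then Lemma \ref{lem:NonElementary} gives condition (b).

By Lemma \ref{lem:Spine}(1), a path in $M$ with at most $K$ edges has length at most
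\[
 K(4R+1)\, C\log(2n^c)
\]
on each $Y \in \F$. Choose $c$, depending only on $\delta$, so that this is at most $\log n$ for all large $n$. Then Lemma \ref{lem:FewValues} gives condition (a) with $q = n^{240}$. By Lemma \ref{lem:Injective} and Theorem \ref{thm:Connections},
\[
 \#\F = \#\A \leq n^{240\delta' N} \leq n^{\delta n}
\]
for all large $n$. \qed

\section{Entropy and approximate groups}
\label{sec:Entropy}

We now prepare the proof of Theorem \ref{thm:Connections}. All random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information, \emph{with logarithms taken to base $q$}. So a random variable with at most $q$ values has entropy at most 1.

The goal of this section is the following lemma. It says that if a product of two random matrices is almost independent of both factors, and the factors are almost independent, then the first factor moves some point in a predictable way.

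\begin{lem}
\label{lem:Direction}
 For each $0 < \theta < 1$ there are $0 < \eta < 1$ and $q_0$ so that the following holds for $q \geq q_0$. Let $A$ and $B$ be random elements of $\PSL(\C)$, where $A$ takes at most $q$ values. Suppose
 \[
  I(A;B) + I(A;AB) + I(B;AB) \leq \eta.
 \]
 Then there is a random point $\xi \in \Pp$, which is a function of $A$, so that
 \[
  H(\xi, A\xi) \leq \theta.
 \]
\end{lem}

\subsection{Sets with large multiplicative energy}
A finite subset $W$ of a group is a \textbf{$Q$-approximate group} if it is symmetric, contains the identity, and satisfies $W \cdot W \subset F \cdot W$ for a symmetric set $F$ with $\#F \leq Q$. For finite sets $S_1, S_2$, let $E(S_1,S_2)$ be the number of solutions of $ab = a'b'$ with $a, a' \in S_1$ and $b, b' \in S_2$. We use two published results. In both, $Q \geq 2$.

\begin{itemize}
 \item Tao's non-commutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Tao08}. If $E(S_1,S_2) \geq (\#S_1 \, \#S_2)^{3/2}/Q$, then some left translate of a $Q^C$-approximate group contains at least $Q^{-C}\#S_1$ elements of $S_1$.
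 \item The theorem of Breuillard, Green and Tao \cite[Theorem 2.5]{BGT11}, applied to $\PSL(\C) < \mathrm{GL}_3(\C)$. A $Q$-approximate group in $\PSL(\C)$ is covered by $Q^C$ left cosets of a nilpotent subgroup. For $\mathrm{SL}_2$, results of this kind go back to Elekes--Kir\'aly, Helfgott and Chang; see \cite[Section 2]{BGT11}.
\end{itemize}

\begin{lem}
\label{lem:Energy}
 Let $S_1, S_2 \subset \PSL(\C)$ be finite and non-empty, and let $Q \geq 2$. If $E(S_1,S_2) \geq (\#S_1 \, \#S_2)^{3/2}/Q$, then there are $z, z' \in \Pp$ so that $az = z'$ for at least $Q^{-C}\#S_1$ elements $a \in S_1$.
\end{lem}

\begin{proof}
 By the two results above, at least $Q^{-C}\#S_1$ elements of $S_1$ lie in one left coset of a nilpotent subgroup. If this subgroup is non-trivial, it has a non-trivial central element, and it permutes the one or two fixed points of that element. So it has a subgroup of index at most 2 that fixes a point $z$. The map $a \mapsto az$ is constant on each left coset of this smaller subgroup.
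\end{proof}

\subsection{Proof of Lemma \ref{lem:Direction}}
Let $0 < \kappa < 1$. We will choose $\kappa$ in terms of $\theta$, and then $\eta$ and $q_0$ in terms of $\theta$ and $\kappa$.

For a random variable $V$, let $\imath(V)$ be $-\log_q$ of the probability of the value that $V$ takes. Any two of $A$, $B$ and $AB$ determine the third. So the three pairs have the same value of $\imath$, which we call $\jmath$.

The variable $D = \imath(A) + \imath(B) - \jmath$ has mean $I(A;B) \leq \eta$. The mean of $q^{-D}$ is a sum of terms $\Pr(A = a)\Pr(B = b)$ over distinct pairs $(a,b)$, so it is at most 1. Thus the negative part of $D$ has mean at most $1/\log q$, and $|D|$ has mean at most $\eta + 2/\log q$. The same holds for the other two pairs. Also, $\Pr(\imath(A) > 2) \leq 1/q$.

So if $\eta$ is small and $q$ is large, Markov's inequality gives an event $\Omega$ of probability at least $1 - \theta/8$ on which $\imath(A) \leq 2$ and all three variables $|D|$ are at most $\kappa$. On $\Omega$, we have
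\begin{equation}
\label{eq:Typical}
 |\imath(B) - \imath(A)| \leq 2\kappa, \qquad |\imath(AB) - \imath(A)| \leq 2\kappa, \qquad \jmath \geq 2\,\imath(A) - 3\kappa.
\end{equation}

\begin{cla}
\label{cla:OnePiece}
 There is a universal constant $C_1$ so that the following holds for large $q$. If $\Pr(A \in S) \geq \theta/4$, then there are $z, z' \in \Pp$ with
 \[
  \Pr(A \in S \text{ and } Az = z') \geq q^{-C_1\kappa}.
 \]
\end{cla}

\begin{proof}
 Cover $[0,2]$ by at most $3/\kappa$ intervals of length $\kappa$. For one of them, say $[t, t+\kappa]$, the event
 \[
  \Omega' = \Omega \cap \{A \in S\} \cap \{t \leq \imath(A) \leq t + \kappa\}
 \]
 has probability at least $\theta\kappa/24$. For large $q$, this is at least $q^{-\kappa}$, and $q^\kappa \geq 2$.

 Let $S_1$, $S_2$ and $S_3$ be the sets of values that $A$, $B$ and $AB$ take on $\Omega'$. By (\ref{eq:Typical}),
 \[
  \#S_1 \leq q^{t+\kappa} \quad \text{and} \quad \#S_2, \#S_3 \leq q^{t+3\kappa}.
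 \]
 Each value that $(A,B)$ takes on $\Omega'$ has probability at most $q^{-2t+3\kappa}$. So there are at least $q^{2t-4\kappa}$ pairs $(a,b) \in S_1 \times S_2$ with $ab \in S_3$. In particular, $\#S_1 \geq q^{t-7\kappa}$. By the Cauchy--Schwarz inequality,
 \[
  E(S_1,S_2) \geq \frac{q^{4t-8\kappa}}{\#S_3} \geq q^{3t-11\kappa} \geq q^{-17\kappa}(\#S_1 \, \#S_2)^{3/2}.
 \]
 So Lemma \ref{lem:Energy} gives $z, z'$ so that $az = z'$ for at least $q^{t - C\kappa}$ elements $a \in S_1$. Each of them lies in $S$, and satisfies $\Pr(A = a) \geq q^{-t-\kappa}$.
\end{proof}

Start with the set $S$ of all values of $A$. As long as $\Pr(A \in S) \geq \theta/4$, apply Claim \ref{cla:OnePiece}, define $\xi = z$ on the piece $\{a \in S \mid az = z'\}$, and remove this piece from $S$. The process stops after at most $q^{C_1\kappa}$ steps. Define $\xi = \infty$ on what remains.

The pair $(\xi, A\xi)$ is constant on each removed piece. The remainder has probability less than $\theta/4$, and the pair takes at most $q$ values there. So
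\[
 H(\xi, A\xi) \leq \log_q(q^{C_1\kappa} + 1) + \theta/4.
\]
This is at most $\theta$ if $\kappa = \theta/(2C_1)$ and $q$ is large. \qed

\section{Proof of Theorem \ref{thm:Connections}}
\label{sec:ProofConnections}

\subsection{Idea of proof}
We choose a connection in $\A$ at random, and bound its entropy.
\begin{itemize}
 \item We reveal the holonomies of a bounded number of random walks from each vertex. This costs little entropy, because there are few vertices. Afterwards, two fresh walks from the same vertex have almost independent holonomies. This is the pinning, or correlation rounding, argument of Montanari \cite{Mon08} and Raghavendra--Tan \cite{RT12}.
 \item By (a), there is a scale at which doubling the length of a walk hardly increases the entropy of its holonomy. At this scale, Lemma \ref{lem:Direction} gives a point at each vertex that is moved predictably. The use of a product theorem at a scale where a walk stops spreading follows Bourgain and Gamburd \cite{BG08}. Here, however, the entropy comes from the connection and not from the walk.
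 \item We transport three such points to one vertex. By (b), they are usually distinct. A M\"obius map is determined by the images of three points, so the holonomy itself is predictable.
\end{itemize}

\subsection{Random walks}
We may assume that $\delta < 1$ and that $\A$ is not empty. Let $\theta = \delta/68$, and let $\eta$ and $q_0$ be given by Lemma \ref{lem:Direction}. Choose an integer $J \geq 5/(\theta\eta)$, and set
\[
 K = 2^J, \qquad T = J(J+1), \qquad \epsilon = \frac{\delta}{2\big(T(J+1) + 2\big)}.
\]
By (a), the set $\A$ is finite. Let $A$ be uniformly distributed on it.

A \textbf{$k$-walk from $v$} is a random path with $k$ edges that starts at $v$, and at each step follows a uniformly random oriented edge leaving its current vertex. A random vertex is \textbf{stationary} if it is chosen with probability proportional to its degree, and a walk is stationary if its initial vertex is. We use three standard properties. A stationary 1-walk is a uniformly random oriented edge. The reverse of a stationary $k$-walk is a stationary $k$-walk. If $p$ and $r$ are $k$-walks chosen independently from the same stationary vertex, then $\bar r p$ is a stationary $2k$-walk. Its holonomy is $A_pA_r^{-1}$.

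All walks below are independent of $A$. \emph{Entropies are always computed with the walks held fixed, so that only $A$ is random. The symbol $\E$ denotes the average over all the walks and vertices chosen.}

\subsection{Choosing a scale}
A \textbf{round} consists of one $2^j$-walk from $v$, for each $v \in U$ and each $0 \leq j \leq J$, all chosen independently. Take $T$ independent rounds. For $0 \leq t \leq T$, let $Z_t$ be the list of the holonomies of the walks in the first $t$ rounds. By (a),
\begin{equation}
\label{eq:PinCost}
 H(Z_t) \leq T(J+1)\,\#U.
\end{equation}

Let $p$ and $r$ be new $2^j$-walks, chosen independently from a stationary vertex. Set
\[
 h_j(t) = \E\, H(A_p \mid Z_t) \quad \text{and} \quad m_j(t) = \E\, I(A_p ; A_r \mid Z_t).
\]
By (a), we have $0 \leq h_j(t) \leq 1$ for $j \leq J$. Round $t+1$ contains a $2^j$-walk from the initial vertex of $p$, and this walk can play the role of $r$. So
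\[
 h_j(t+1) \leq \E\, H(A_p \mid A_r, Z_t) = h_j(t) - m_j(t).
\]
Summing, we get $\sum_{t<T}\sum_{j \leq J} m_j(t) \leq J+1$. So we can fix $t < T$ with
\begin{equation}
\label{eq:Pinning}
 \sum_{j=0}^{J} m_j(t) \leq \frac 1J.
\end{equation}
From now on, we drop $t$ from the notation.

For $j < J$,
\[
 h_{j+1} = \E\, H(A_pA_r^{-1} \mid Z) \geq \E\, H(A_pA_r^{-1} \mid A_r, Z) = h_j - m_j.
\]
Together with (\ref{eq:Pinning}), this gives
\begin{equation}
\label{eq:Monotone}
 h_0 \leq h_j + 1/J \quad \text{for all } j \leq J.
\end{equation}
Since $h_J - h_0 \leq 1$, there is some $j < J$ with $h_{j+1} - h_j \leq 1/J$. Fix this $j$, and let $k = 2^j$.

For two paths $p$ and $r$ from the same vertex, let
\[
 \Delta(p,r) = I(A_p ; A_r \mid Z) + I(A_p ; A_pA_r^{-1} \mid Z) + I(A_r ; A_pA_r^{-1} \mid Z).
\]
If $p$ and $r$ are $k$-walks chosen independently from a stationary vertex, then each of the last two terms has average $h_{j+1} - (h_j - m_j)$. So
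\begin{equation}
\label{eq:Delta}
 \E\, \Delta(p,r) \leq 5/J \leq \theta\eta.
\end{equation}

\subsection{Points that are moved predictably}
For each $u \in U$, choose two new independent $k$-walks $r_u$ and $r'_u$ from $u$. Hold all walks fixed, and condition on a value of $Z$. If the pair $(A_{r_u}, A_{r'_u}^{-1})$ then satisfies the hypothesis of Lemma \ref{lem:Direction}, let $\xi_u$ be the point that the lemma gives. Otherwise, let $\xi_u = \infty$. This defines $\xi_u$ as a function of $A$.

By Markov's inequality, the second case has probability at most $\Delta(r_u,r'_u)/\eta$. In that case, $(\xi_u, A_{r_u}\xi_u)$ takes at most $q$ values. So by (\ref{eq:Delta}), for a stationary vertex $u$,
\begin{equation}
\label{eq:Points}
 \E\, H(\xi_u, A_{r_u}\xi_u \mid Z) \leq 2\theta.
\end{equation}

A point that is moved predictably by one path is moved predictably by most others:

\begin{cla}
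\label{cla:Transfer}
 Let $p$ and $r$ be paths from the same vertex, and let $\zeta \in \Pp$ be any function of $A$. Then
 \[
  H(\zeta, A_p\zeta \mid Z) \leq 2H(\zeta, A_r\zeta \mid Z) + \Delta(p,r).
 \]
\end{cla}

\begin{proof}
 Let $V = (\zeta, A_r\zeta)$. The point $A_p\zeta = (A_pA_r^{-1})(A_r\zeta)$ is a function of $(A_p, V)$, and also a function of $(A_pA_r^{-1}, V)$. Therefore
 \begin{align*}
  H(A_p\zeta \mid V, Z) & \leq I(A_p ; A_pA_r^{-1} \mid V, Z) \\
   & \leq I(A_p ; A_pA_r^{-1} \mid Z) + H(V \mid Z).
 \end{align*}
 Now add $H(V \mid Z)$ to both sides.
\end{proof}

\subsection{Three points at one vertex}
Let $v$ be a new stationary vertex, and let $p_0, p_1, p_2, p_3$ be new independent $k$-walks from $v$. For $i = 1,2,3$, let $u_i$ be the final vertex of $p_i$, and set
\[
 \zeta_i = A_{p_i}^{-1}\xi_{u_i}.
\]

The vertex $u_i$ is stationary. Given $u_i$, the paths $\bar p_i$ and $r_{u_i}$ are independent $k$-walks from it. Apply Claim \ref{cla:Transfer} to these two paths and the point $\xi_{u_i}$. By (\ref{eq:Delta}) and (\ref{eq:Points}),
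\[
 \E\, H(\xi_{u_i}, \zeta_i \mid Z) \leq 5\theta.
\]
Now $\xi_{u_i} = A_{p_i}\zeta_i$. So we can apply the claim again, to the paths $p_0$ and $p_i$ and the point $\zeta_i$. This gives
\begin{equation}
\label{eq:ThreePoints}
 \E\, H(\zeta_i, A_{p_0}\zeta_i \mid Z) \leq 11\theta \quad \text{for } i = 1,2,3.
\end{equation}

\begin{cla}
\label{cla:Distinct}
 The probability, over both $A$ and the walks, that two of $\zeta_1, \zeta_2, \zeta_3$ coincide is at most $2\epsilon$.
\end{cla}

\begin{proof}
 Fix $A$, the rounds, and all the walks $r_u$ and $r'_u$. This fixes the map $\xi : U \to \Pp$. For a vertex $w$ and an integer $l \geq 1$, take an $l$-walk $p$ from $w$, with final vertex $u$. Let $a_l(w)$ be the probability of the most likely value of $A_p^{-1}\xi_u$.

 Let $l \geq 2$, and condition on the first edge $e$ of $p$. Since $A_e$ is a bijection of $\Pp$, we see that $a_l(w)$ is at most the average of $a_{l-1}$ at the final vertex of $e$. So for a stationary vertex $v$,
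 \[
  \E\, a_k(v) \leq \E\, a_1(v).
 \]
 Let $\xi'_w$ be a most likely value when $l = 1$. Then
 \[
  \E\, a_1(v) = \frac{1}{2N}\, \#\{e : w \to u \mid A_e\xi'_w = \xi_u\} \leq \frac\epsilon2
 \]
 by (b). Given $v$, the points $\zeta_1, \zeta_2, \zeta_3$ are independent, and any two agree with probability at most $a_k(v)$. So the probability in question is at most $3\epsilon/2$.
\end{proof}

If $\zeta_1, \zeta_2, \zeta_3$ are distinct, then the three pairs $(\zeta_i, A_{p_0}\zeta_i)$ determine $A_{p_0}$. In any case, $A_{p_0}$ takes at most $q$ values. So (\ref{eq:ThreePoints}) and Claim \ref{cla:Distinct} give
\[
 h_j = \E\, H(A_{p_0} \mid Z) \leq 33\theta + 2\epsilon.
\]
By (\ref{eq:Monotone}), it follows that $h_0 \leq 34\theta + 2\epsilon$.

Finally, a connection is determined by its values on the $N$ edges, and $h_0$ is the average of $H(A_e \mid Z)$ over the edges and the rounds. Using (\ref{eq:PinCost}) and $\#U \leq \epsilon N$, we conclude that
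\[
 \log_q \#\A = H(A) \leq \E\, H(Z) + Nh_0 \leq \big(T(J+1)\epsilon + 34\theta + 2\epsilon\big)N = \delta N.
\]
This proves Theorem \ref{thm:Connections}. \qed

\section{Proof of Theorem \ref{thm:Main}}
\label{sec:ProofMain}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:Upper}]
 Take $c$ from Proposition \ref{prop:OneSpine}, with $\delta/2$ in place of $\delta$. If $\Lambda(Y) \subset \Lambda(X)$, then $\sys(Y) \geq n^{-c}$. So $Y$ has a spine for $s = n^{-c}$. By Lemma \ref{lem:CountSpines} and Proposition \ref{prop:OneSpine}, the number of isometry classes in genus $g$ is at most
 \[
  C^n n^{2g} \cdot n^{\delta n/2}.
 \]
 For large $n$, this is at most $n^{2g + \delta n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Isospectral}]
 Isospectral closed surfaces have the same genus and, by Huber's theorem, the same lengths of closed geodesics \cite[Chapter 9]{Bus92}. Apply Theorem \ref{thm:Upper} with $n = 2g-2$ and with $\delta/3$ in place of $\delta$. We have $g^{-c} \geq n^{-c}$, and $n^{2g + \delta n/3} \leq g^{(2+\delta)g}$ for large $g$.
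\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:Lower}]
 The thrice-punctured sphere is $X_0 = \Hh/\Gamma$, where $\Gamma$ is the level 2 congruence subgroup of $\PSL(\Z)$. This group is freely generated by
 \[
  a = \begin{pmatrix} 1 & 2 \\ 0 & 1 \end{pmatrix} \quad \text{and} \quad b = \begin{pmatrix} 1 & 0 \\ 2 & 1 \end{pmatrix}.
 \]
 The diagonal entries of an element of $\Gamma$ have product $1$ modulo 4, so its trace is $2$ modulo 4. The trace of $a^{2k}b$ is $2 + 8k$. As $k$ ranges over $\Z$, its absolute value ranges over all positive integers that are $2$ modulo 4. So, as Lakeland observed \cite{Lak17}, the subgroup $\Gamma_0 = \langle a^2, b \rangle$ has the same traces as $\Gamma$, up to sign. Thus any index $n$ subgroup containing $\Gamma_0$ gives a surface of area $2\pi n$ with length set $\Lambda(X_0)$.

 Let $\Gamma$ act on $\{1, \dots, n\}$, where $a$ acts as $(1\ 2)(3\ 4 \cdots n)$, and $b$ acts as any permutation with $b(1) = 1$ and $b(2) = 3$. The action is transitive, and the stabilizer of $1$ contains $\Gamma_0$. Since $2 = a(1)$ and $3 + i = a^iba(1)$ for $0 \leq i \leq n-3$, the stabilizer determines the action. So we get $(n-2)!$ different subgroups.

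 It remains to bound how many of them give isometric surfaces. Let $\Theta$ be the set of isometries $f$ of $\Hh$ with $f\Gamma_0f^{-1} \subset \Gamma$. We claim that $\Theta$ is a finite union of cosets $\Gamma f_1, \dots, \Gamma f_m$. Fix $o \in \Hh$. If $f \in \Theta$, then the non-commuting elements $fa^2f^{-1}$ and $fbf^{-1}$ of $\Gamma$ move $f(o)$ a bounded distance. So the image of $f(o)$ in $X_0$ cannot be deep in a cusp. After multiplying $f$ on the left by an element of $\Gamma$, we may assume that $f(o)$ lies in a fixed compact set. Then there are finitely many possibilities for the pair $(fa^2f^{-1}, fbf^{-1})$, and this pair determines $f$. This proves the claim.

 Suppose two of our subgroups, $\Gamma_1$ and $\Gamma_2$, give isometric surfaces. Then $\Gamma_2 = f\Gamma_1f^{-1}$ for some isometry $f$, and $f \in \Theta$. So $\Gamma_2$ is conjugate in $\Gamma$ to one of the $m$ groups $f_i\Gamma_1f_i^{-1}$. A subgroup of index $n$ has at most $n$ conjugates. Hence each isometry class occurs at most $mn$ times, where $m$ is a universal constant.
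\end{proof}

\subsection{Combining the bounds}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
 The surfaces in Theorem \ref{thm:Lower} have systole $2\cosh^{-1}(3) > 3$. So
 \[
  N(n,s_n) \geq \frac{(n-2)!}{Cn} = n^{(1-o(1))n}.
 \]
 For the other direction, fix $\delta > 0$, and take $c$ from Theorem \ref{thm:Upper}. For large $n$, we have $s_n \geq n^{-c}$. A surface of area $2\pi n$ has genus $g$ with $2g \leq n+2$. Summing the bound in Theorem \ref{thm:Upper} over $g$ gives
 \[
  N(n,s_n) \leq (n+2)\, n^{n + 2 + \delta n}.
 \]
 Since $\delta$ is arbitrary, $N(n,s_n) = n^{(1+o(1))n}$.
\end{proof}

\end{document}
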